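# Failure of the inviscid limit at a sharp edge: drag, the Kutta condition and lift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vanishing viscosity limit fails in the energy norm for a fixed body with a cusped edge, such as a flat plate in two dimensions or a disk in three. There is no forcing, and the data do not depend on the viscosity. The result holds for every Leray–Hopf solution, with the no-slip condition or any Navier condition with nonnegative friction. After an impulsive start, the work done against drag up to a small time $T$ is bounded above, and on average below, by multiples of $T^{2/3}$, uniformly in the viscosity. In the plane we derive the Kutta condition and show that the limit fails for generic smooth compactly supported data. For a symmetric cusped airfoil with small wall friction, we identify the true limit to first order in the angle of attack. It is Wagner's vortex-sheet flow, whose circulation and lift tend to the Kutta–Joukowski values.

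## 1. Introduction

Let $B\subset\mathbb R^d$ be a compact body, $\Omega=\mathbb R^d\setminus B$, and $U$ a constant vector. We study
$$
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,\qquad u\to U\ \text{at infinity},\qquad u(0)=u_0,
$$
with the boundary conditions
$$
u\cdot n=0,\qquad (2\nu\,Du\,n+\alpha u)_{\rm tan}=0\quad\text{on }\partial\Omega .
$$
Here $Du$ is the symmetric gradient and $n$ is the outer normal of $\Omega$. The friction $\alpha\in[0,\infty]$ may depend on $\nu$, and $\alpha=\infty$ means no slip.

The inviscid limit problem asks whether $u$ converges in $L^\infty_tL^2_x$, as $\nu\to0$, to the Euler solution with the same data. For potential data, convergence would imply that drag and lift vanish in the limit. This is the high-Reynolds-number form of d'Alembert's paradox [EQ].

### 1.1. Previous results

**Convergence.** On smooth boundaries the limit holds for Navier conditions with fixed slip length [IP]. Paddick [Pa] proved it on the half-plane for $\alpha=c\nu^{1-\beta}$, $\beta<1$, and his argument needs only $\alpha\to0$; see also [BT]. With no slip, convergence is known for short times for data analytic near the wall [SC, Ma, KVW]. In general it is equivalent to vanishing dissipation in a layer of width $O(\nu)$, by Kato's theorem [Ka].

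**Instability.** Boundary layer expansions can be unstable [Gr], even at order one in $L^\infty$ [Pa, GN, QR]. These instabilities vanish in the energy norm and do not contradict convergence.

**Separation and drag.** Vasseur and Yang [VY] proved unconditional upper bounds on the distance to a regular Euler solution and on the work of friction. Quan and Eyink [QE] proved conditional uniqueness of d'Alembert's flow among inviscid limits. A recent account of the problem is [CB]. To my knowledge, no viscosity-independent lower bound on the distance to the Euler flow, or on the drag after an impulsive start, was known for any fixed body.

**Sharp edges.** The Euler and Navier–Stokes equations around plates and singular obstacles were solved in [La1, La2, GL]. The Euler velocity is generally unbounded at an edge. Helmholtz [He] asserted that a real flow separates there instead. Aerodynamics postulates the *Kutta condition*, which says that the singularity is absent. This postulate underlies the Kutta–Joukowski lift, Wagner's starting flow [Wa], and the $t^{2/3}$ law for the starting vortex [Kd, Pu]. Its justification has rested on experiments, computations, linear models and formal asymptotics [BS, Cr].

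### 1.2. Setting

Write points as $X=(x,y)\in\mathbb R^{d-1}\times\mathbb R$, and put $z=x+iy$ when $d=2$. We consider the following bodies.

* **Planar bodies.** $B$ is an embedded $C^3$ arc, or the closure of a Jordan domain whose boundary is $C^3$ except at finitely many points (at least one). The endpoints or exceptional points are the *edges*. Near each edge, in suitable Cartesian coordinates,
$$
B=\{x\le0,\ h_-(x)\le y\le h_+(x)\},\qquad h_\pm\in C^3((-\infty,0]),\quad h_\pm(0)=h_\pm'(0)=0. \tag{1}
$$
We extend $h_\pm$ by zero to $x>0$.
* **The disk** $B=\{|x|\le1,\ y=0\}\subset\mathbb R^3$. Its edge is its rim.

The two faces of a plate are counted separately in $\partial\Omega$. Let $r$ be the distance to the edges, and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\Omega)$. For $G:\Omega\to\mathbb R^{d-1}$, put
$$\nabla^\perp G=(\partial_yG,-\operatorname{div}_xG).$$

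The model edge singularity is
$$S=\nabla^\perp\operatorname{Re}\sqrt z,\qquad |S|=\tfrac12r^{-1/2}.$$
The root is continuous in $\Omega$ near the edge and positive for $z>0$. For the disk we use this planar field in each meridian half-plane, with $z=|x|-1+iy$.

Let $u^E$ be the potential flow past $B$ with velocity $U$ at infinity and no circulation. It is a steady Euler solution, and it exerts no force on $B$. An impulsive start corresponds to $u_0=u^E$. At each edge,
$$u^E=KS+o(r^{-1/2}),$$
and $K\ne0$ unless $U$ lies in one particular hyperplane (Lemma 1). For a flat plate or the disk, this is the hyperplane containing the body.

We write $I_e(t)$ for the integral over $[0,t]$ of $e\cdot(\text{force on }B)$. Thus $I_U$ is the work done against drag. Let $\mathcal D(t)$ be the energy dissipated up to time $t$. Both are defined precisely in Section 2. Put
$$
\mathcal E(t)=\tfrac12\|u(t)-u_0\|^2+\mathcal D(t),\qquad [g]_T=\frac1T\int_0^Tg\,dt .
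$$

### 1.3. Results

**Theorem A (drag and separation).** *Let $u_0=u^E$, and suppose $K\neq0$ at some edge. There are $c,C,\nu_0,T_0>0$, depending only on $B$ and $U$, such that the following hold for all $0<\nu\le\nu_0$, all $\alpha\in[0,\infty]$ and every Leray–Hopf solution.*

*(a) For every $T\ge\nu$,*
$$[I_U]_T\ \ge\ [\mathcal E]_T\ \ge\ c\min(T,1)^{2/3}.$$

*(b) For $\nu\le T\le T_0$,*
$$
\sup_{t\le T}\mathcal E(t)\le\sup_{t\le T}I_U(t)\le CT^{2/3},\qquad 
\big\|[u-u^E]_T\big\|_{L^2(\{r<CT^{2/3}\})}\ge cT^{1/3}.
$$
*In particular,*
$$cT^{1/3}\le\|u-u^E\|_{L^\infty(0,T;L^2)}\le CT^{1/3}.$$

*(c) Let $T\le T_0$, and let $u^*$ be any weak limit of solutions with $\nu\to0$. The lower bound in (b) holds for $u^*$. The vorticity of $[u^*]_T$ has total variation at least $cT^{1/3}$ in the open fluid region $\Omega\cap\{r<CT^{2/3}\}$.*

So the inviscid limit fails on every time interval, even weakly, and the drag does not tend to zero. The exponents are those predicted by the similarity theory of the starting vortex.

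The failure is not caused by the singularity of the initial velocity, as the next theorem shows. Let $H$ be the $L^2$ closure of the space $C^\infty_{c,\sigma}(\Omega)$ of divergence-free test fields. By a *Yudovich solution* we mean a distributional Euler solution in $C_w([0,T];H)$ with initial value $u_0$ and vorticity in $L^\infty(0,T;L^1\cap L^\infty)$. For a chosen edge, $N_\ell$ denotes its $\ell$-neighbourhood in $\Omega$.

**Theorem B (Kutta condition and generic failure).** *Let $d=2$, and fix an edge.*

*(a) Fix $U$, $u_0$ and $T>0$. There are $C,\ell_0>0$ such that, for all $\alpha\in[0,\infty]$, $\ell\le\ell_0$, $\nu\le\min(\ell,T)$ and $K\in L^2(0,T)$,*
$$
\int_0^TK^2dt\le\frac C\ell\int_0^T\|u-K(t)S\|^2_{L^2(N_\ell)}dt+C\ell^{1/3}.
$$
*In particular, let $u^*$ be a strong $L^2_{t,X}$ inviscid limit near the edge. If $\int_0^T\|u^*-K(t)S\|_{L^2(N_\ell)}^2dt=o(\ell)$, then $K=0$ almost everywhere.*

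*(b) Let $U=0$. There is an open dense set of $u_0\in C^\infty_{c,\sigma}(\Omega)$ with the following property. For every $T>0$ and all sequences $\nu_n\to0$, $\alpha_n\in[0,\infty]$, the solutions $u_n$ do not converge in $L^2((0,T)\times\Omega)$ to any Yudovich solution.*

*Part (b) also holds in a bounded simply connected domain whose boundary is $C^3$ apart from one or more edges of the form (1).*

Our last result identifies the limit. A *symmetric airfoil* is a planar body with interior, symmetric about the $x$-axis, with a single edge. The edge is at the origin and has the form (1), with $h_-=-h_+$ and $h_+''(0)=0$. The airfoil need not be thin.

Choose the unit of length so that the conformal map $F:\Omega\to\{|\sigma|>1\}$ satisfies $F(z)=z+O(1)$ at infinity. Let $V_1,V_2$ be the potential flows with $U=e_1,e_2$. Let $Z(t)>0$ be the trajectory of $V_1$ that leaves the edge at time $0$, and put
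$$s(t)=F(Z(t)),\qquad k=\frac{s+1}{s-1}.$$
Wagner's equation for the shed circulation $\Gamma$ is
$$
\int_0^tk(t-t')\,d\Gamma(t')=4\pi\qquad\text{for a.e. }t>0. \tag{2}
$$
It has a unique nondecreasing solution with $\Gamma(0)=0$ (Lemma 5). With $\mathcal G$ the Dirichlet Green function of $\Omega$, define the wake velocity and the lift by
$$
W(t)=\nabla^\perp\!\int_0^t\mathcal G(\cdot,Z(t-t'))\,d\Gamma(t'),\qquad 
\mathsf L(t)=\int_0^t(s-s^{-1})'(t-t')\,d\Gamma(t').
$$

**Theorem C (Kutta–Joukowski lift).** *Let $B$ be a symmetric airfoil, $U=e_1+\gamma e_2$ and $u_0=u^E$. For each $T>0$, as $\gamma\to0$ and $(\nu+\alpha)/\gamma^2\to0$,*
$$
\sup_{t\le T}\|u(t)-u^E-\gamma W(t)\|=o(\gamma),\qquad 
\sup_{t\le T}\Big|I_{e_2}(t)-\gamma\int_0^t\mathsf L\Big|=o(\gamma).
$$
*As $t\to\infty$, we have $\Gamma(t)\uparrow4\pi$, and $\mathsf L(t)\to4\pi$ outside a null set.*

In these units, $4\pi\gamma$ is the Kutta–Joukowski value of both the circulation and the lift. In Paddick's range $\alpha=c\nu^{1-\beta}$, $\beta<1$, one may let $\nu\to0$ first, then $\gamma\to0$, then $t\to\infty$.

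### 1.4. Method and scope

The field $KS$ pulls on the edge with a tangential force $\pi K^2/4$. This is the classical edge suction, and its loss at a sharp edge is a familiar modelling principle [Pol]. We turn that principle into an estimate.

At a cusp there are divergence-free Lipschitz test fields that are tangent to both faces and do not vanish at the tip. They detect the suction but not the wall pressure. The only wall force they see is friction. A Kato corrector shows that friction cannot concentrate at the edge, whether or not the dissipation vanishes. The flow must therefore change.

The argument needs the cusp. It does not cover wedges of positive angle or the $|x|^{3/2}$ cusp of the Joukowski profile, and the no-slip problem for smooth boundaries remains open. We do not prove anomalous dissipation or a positive infinite-time mean drag. Theorem C, unlike Theorems A and B, requires slip.

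## 2. Preliminaries

Constants never depend on $\nu$, $\alpha$ or the choice of solution. We assume $\nu\le1$. Fix a smooth cutoff $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

### 2.1. Solutions and forces

Near an edge, $\Omega$ splits into the Lipschitz regions $\{y>h_+\}$ and $\{y<h_-\}$, with $h_\pm=0$ for the disk. The trace, Korn, Sobolev and local compactness theorems apply piece by piece.

Let $\mathcal V\subset H$ be the space of divergence-free $H^1(\Omega)$ fields that are tangent to $\partial\Omega$ if $\alpha<\infty$, and vanish there if $\alpha=\infty$. Put
$$
\mathcal A(u,\phi)=2\nu\langle Du,D\phi\rangle+\alpha\int_{\partial\Omega}u\cdot\phi,\qquad \mathcal D(t)=\int_0^t\mathcal A(u,u),\qquad w=u-u_0 .
$$
The boundary term is omitted if $\alpha=\infty$.

An *extension* of a vector $e$ is a divergence-free $\Phi\in H^1(\Omega)$ equal to $e$ near $B$. Fix a smooth compactly supported extension $\Phi_U$ of $U$. A weak solution is a field with $u-U+\Phi_U\in C_w([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);\mathcal V)$ such that
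$$
\langle w(t),\phi\rangle+\int_0^t\big(\langle u\cdot\nabla u,\phi\rangle+\mathcal A(u,\phi)\big)=0\qquad(\phi\in\mathcal V,\ t\ge0). \tag{3}
$$
For any extension $\Phi$ of $e$, define
$$
I_e(t)=-\langle w(t),\Phi\rangle-\int_0^t\big(\langle u\cdot\nabla u,\Phi\rangle+2\nu\langle Du,D\Phi\rangle\big). \tag{4}
$$
By (3), this does not depend on $\Phi$. For regular flows it is the time integral of the usual surface force.

A *Leray–Hopf solution* is a weak solution that satisfies, for all $t$,
$$
\tfrac12\|u(t)-U\|^2+\mathcal D(t)\le\tfrac12\|u_0-U\|^2+I_U(t). \tag{5}
$$
This is the usual energy inequality for $u-U+\Phi_U$, rearranged. Galerkin's method gives such solutions, and they are unique when $d=2$.

Taking $\Phi=\Phi_U$ in (4) and integrating by parts gives
$$|I_U(t)|\le C\|w(t)\|+C\int_0^t(1+\|u-U\|^2).$$
By (5) and Gronwall's lemma,
$$
\sup_{t\le T}\mathcal E(t)\le C(B,U,u_0,T). \tag{6}
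$$
If $u_0=u^E$, then $w\in H$ is orthogonal to the gradient $u^E-U$. In that case (5) becomes
$$
\mathcal E(t)\le I_U(t). \tag{7}
$$

### 2.2. The potential flow

**Lemma 1.** *We have $u^E=\nabla^\perp G^E$, where $G^E=0$ on $\partial\Omega$ and, on bounded sets,*
$$|\nabla^jG^E|\le Cr^{1/2-j}\qquad(j=0,1,2).$$
*At infinity, $\nabla^j(u^E-U)=O(|X|^{-d-j})$. At each edge, $u^E=KS+o(r^{-1/2})$, where $K$ is a nonzero linear function of $U$.*

*Proof.* Let $d=2$, and let $F:\Omega\to\{|\sigma|>1\}$ be conformal with $F(z)=z/\kappa+O(1)$, $\kappa>0$. Away from the edges, $F$ is $C^{2,1/2}$ up to each face and $F'\ne0$. At an edge, $\sqrt z\,F'(z)$ has a finite nonzero limit. These are the Kellogg–Warschawski theorem and its version for corners of opening $2\pi$ [Pom, Theorems 3.5, 3.6, 3.9].

Let $\sigma_*$ be the image of the edge. If $\widetilde G$ is $C^1$ up to the unit circle and vanishes on it, the chain rule gives
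$$
\nabla^\perp(\widetilde G\circ F)=KS+o(r^{-1/2}),\qquad K=c_*\,\partial_{|\sigma|}\widetilde G(\sigma_*), \tag{8}
$$
where $c_*>0$ depends only on the edge.

Now $G^E=\kappa\operatorname{Im}(\overline UF+U/F)$, so $K=2c_*\kappa\operatorname{Im}(\overline U\sigma_*)$. This formula for $G^E$ gives the decay at infinity and the bounds for $j=0,1$. The bound for $j=2$ follows from Schauder estimates at scale $r$, applied on each side of $B$.

For the disk, write $U=(U',U_3)$ and $|x|+iy=\cosh(\xi+i\eta)$ with $\xi\ge0$. The classical solution [Lb, §108] is
$$
G^E=yU'-\frac{2U_3}{\pi}\,x\int_0^\xi\frac{d\xi'}{\cosh^3\xi'} .
$$
Near the rim, $\xi=\operatorname{Re}(\sqrt{2z}\,g(z))$ with $g$ holomorphic and $g(0)=1$. The claims follow, with $K=-2\sqrt2\,U_3/\pi$. ∎

## 3. The wall cannot supply the suction

For $\phi\in W^{1,\infty}(\Omega)$ with bounded support, define
$$
R_\phi(t)=\langle w(t),\phi\rangle-\int_0^t\!\!\int_\Omega u\otimes u:\nabla\phi .
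$$
For tangent divergence-free $\phi$, this is the defect in the weak form of the Euler equations. We bound it with Kato's corrector [Ka]. The bound is a local counterpart of the friction estimate of [VY], and it is uniform in $\alpha$.

**Lemma 2.** *Fix $L_0$. Let $G\in W^{2,\infty}(\Omega)$ vanish on $\partial\Omega$ and outside $\{r\le L\}$, where $L\le L_0$. Suppose $|\nabla G|\le M$ and $|\nabla^2G|\le M/L$, and put $\phi=\nabla^\perp G$. If $\nu\le\min(L,T)$, then*
$$
|R_\phi(t)|\le CM\Big(q\,\mathcal E(t)+\frac{LT}{q^2}\Big)\qquad(0\le t\le T,\ 0<q\le1).
$$

*Proof.* The field $\phi$ is divergence-free and tangent. Its support has volume at most $CL^2$ and meets $\partial\Omega$ in a set of measure at most $CL$.

Suppose $\psi\in\mathcal V\cap W^{1,\infty}$ has bounded support and $\mathcal A(\psi,\psi)\le CM^2L/q$. Then (3) and the Cauchy–Schwarz inequality give
$$
|R_\psi(t)|=\Big|\int_0^t\mathcal A(u,\psi)\Big|\le CM\Big(\frac{LT\,\mathcal D(t)}q\Big)^{1/2}\le CM\Big(q\mathcal D(t)+\frac{LT}{q^2}\Big). \tag{9}
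$$

*Case $\alpha<1/q$.* Here $\phi\in\mathcal V$ and $\mathcal A(\phi,\phi)\le CM^2(\nu+\alpha L)\le CM^2L/q$. So (9) applies to $\phi$.

*Case $\alpha\ge1/q$.* Put $\delta=q\nu$ and $\Omega_\delta=\{X\in\Omega:\operatorname{dist}(X,B)<\delta\}$. We claim that
$$
\int_{\Omega_\delta}|u|^2\le C\delta\int_{\partial\Omega}|u|^2+C\delta^2\|Du\|^2. \tag{10}
$$
Cover $\Omega_\delta$, with bounded overlap, by patches of diameter comparable to $\delta$. Choose them uniformly Lipschitz after rescaling, each bordering a portion of a face of measure at least $c\delta^{d-1}$. Near an edge, take the patches above the graph of $h_+$ or below that of $h_-$.

Poincaré's inequality with a boundary term, applied on each patch, gives (10) with $\|\nabla u\|_{L^2(\Omega')}$ in place of $\|Du\|$. Here $\Omega'$ is the part of $\Omega$ in a fixed large ball. Korn's inequality
$$\|\nabla u\|_{L^2(\Omega')}\le C\|Du\|+C\|u\|_{L^2(\partial\Omega)}$$
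then proves the claim.

Choose a smooth $\theta$, equal to $1$ near $B$ and to $0$ on $\Omega\setminus\Omega_\delta$, with $|\nabla^j\theta|\le C\delta^{-j}$. Put $\phi^c=\nabla^\perp(\theta G)$. Since $|G|\le M\operatorname{dist}(\cdot,B)$ and $\delta\le L$,
$$
|\phi^c|\le CM,\qquad|\nabla\phi^c|\le CM/\delta,\qquad|\operatorname{supp}\phi^c|\le C\delta L .
$$
The field $\psi=\phi-\phi^c$ vanishes near $B$, and
$$\mathcal A(\psi,\psi)\le C\nu M^2(1+L/\delta)\le CM^2L/q.$$
So (9) applies to $\psi$.

It remains to bound $R_{\phi^c}$. Since $\nu\le T$,
$$|\langle w,\phi^c\rangle|\le CM(q\nu L)^{1/2}\|w\|\le CM(q\mathcal E+LT).$$
By (10) and $\alpha\ge1/q$,
$$
\Big|\int u\otimes u:\nabla\phi^c\Big|\le CM\Big(\int_{\partial\Omega}|u|^2+q\nu\|Du\|^2\Big)\le CMq\,\mathcal A(u,u).
$$
Integrating in time finishes the proof. ∎

Fix an edge. For small $\ell$, define a test field supported near it by
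$$
\phi_\ell=\nabla^\perp\big((y-h_\pm(x))\chi(r/\ell)\big)\quad(d=2),\qquad 
\phi_\ell=\nabla^\perp\Big(y\,\chi(r/\ell)\frac x{|x|}\Big)\quad(d=3).
$$
In the first formula we use $h_+$ above the body and $h_-$ below it. The two expressions agree for $x>0$. The extended functions $h_\pm$ are $C^{1,1}$, so Lemma 2 applies to $\phi_\ell$ with $M=C$ and $L=\ell$.

**Lemma 3.** *There is $\ell_0\in(0,1]$ such that, for all $\ell\le\ell_0$, $K\in\mathbb R$ and $v\in L^2(N_\ell)$,*
$$
\int v\otimes v:\nabla\phi_\ell\ \ge\ \frac{K^2}2-\frac C\ell\|v-KS\|_{L^2(N_\ell)}^2 .
$$

*Proof.* Let $\phi=\nabla^\perp(y\chi(|z|))$ in the plane, and identify it with $\phi_1+i\phi_2$. It is divergence-free and equals $1$ near the origin. Since $S_1-iS_2=i/(2\sqrt z)$,
$$
S\otimes S:\nabla\phi=\operatorname{Re}\big((S_1-iS_2)^2\,\partial_{\bar z}\phi\big)=-\operatorname{Re}\frac{\partial_{\bar z}\phi}{4z}.
$$
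Because $\partial_{\bar z}(1/z)=\pi\delta_0$, the integral of this function over the plane is $\pi/4$.

Now rescale by $\ell$. The functions $h_\pm(\ell x)/\ell$ tend to zero locally in $W^{2,\infty}$, and the curvature of the rescaled rim tends to zero. By dominated convergence,
$$
\int S\otimes S:\nabla\phi_\ell\ \longrightarrow\ \frac\pi4\quad(d=2),\qquad 2\pi\cdot\frac\pi4\quad(d=3).
$$
Both limits exceed $1/2$. Expand $v=KS+(v-KS)$. Use $|\nabla\phi_\ell|\le C/\ell$ and $\|S\|^2_{L^2(N_\ell)}\le C\ell$, and apply Young's inequality to the cross terms. ∎

**Proposition 4.** *Let $\ell\le\ell_0$, $\nu\le\min(\ell,T)$, $0<q\le1$ and $K\in L^2(0,T)$. For $0\le t\le T$,*
$$
\int_0^tK^2\le\frac C\ell\int_0^t\|u-KS\|^2_{L^2(N_\ell)}+C\Big(q\,\mathcal E(t)+\frac{\ell^2}q+\frac{\ell T}{q^2}\Big). \tag{11}
$$

*Proof.* By the definition of $R_{\phi_\ell}$,
$$\int_0^t\!\!\int u\otimes u:\nabla\phi_\ell=\langle w(t),\phi_\ell\rangle-R_{\phi_\ell}(t).$$
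Bound the left side from below by Lemma 3, and bound $R_{\phi_\ell}$ by Lemma 2. Finally, $|\langle w,\phi_\ell\rangle|\le C\ell\|w\|\le C(q\mathcal E+\ell^2/q)$. ∎

## 4. Proof of Theorem A

In this section $w=u-u^E$.

### 4.1. The lower bound

Apply (11) with the constant $K\ne0$ of Lemma 1. We have
$$\|u-KS\|^2_{L^2(N_\ell)}\le4\mathcal E+o(\ell),$$
where the $o(\ell)$ depends only on $u^E$. For small $\ell$, its contribution is absorbed by the left side of (11).

Put $\tau=\min(T,1)$, $q=\tau^{1/3}$ and $\ell=\lambda\tau^{2/3}$, with $\lambda>0$ small. If $\nu\le\min(T,\lambda^3)$, then $\nu\le\ell$. We obtain
$$
\frac{K^2t}2\le\frac C{\lambda\tau^{2/3}}\int_0^t\mathcal E+C\tau^{1/3}\mathcal E(t)+C\lambda T .
$$
Average over $t\in[0,T]$, divide by $T$, and use $\tau\le T$:
$$
\frac{K^2}4\le\frac C{\lambda\tau^{2/3}}[\mathcal E]_T+C\lambda .
$$
Fix $\lambda$ so that the last term is at most $K^2/8$, and set $\nu_0=\lambda^3$. Together with (7), this proves (a).

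### 4.2. A local formula for the drag

Choose $r_0\le1$ so that $r$ is smooth on $\{0<r<2r_0\}$. For $\ell\le r_0$, put
$$v_0=\nabla^\perp\big(\chi(r/\ell)G^E\big).$$
By Lemma 1, $v_0\in H$ and $\|v_0\|\le C\ell^{1/2}$. We claim that, for $\nu\le\min(\ell,T)$ and $t\le T$,
$$
\big|I_U(t)+\langle w(t),v_0\rangle\big|\le\frac14\mathcal E(t)+C\ell^{-3/2}\int_0^t\mathcal E+CT\ell^{-1/2}. \tag{12}
$$
This is a localized form of the Josephson–Anderson relation between drag and vorticity [Ey].

Let $m$ be the largest integer with $2^m\ell\le r_0$. Put $\chi_j=\chi(r/2^j\ell)$ for $0\le j\le m$. Let $\chi_{m+1}$ be a fixed compactly supported cutoff, equal to $1$ near $B\cup\{r\le r_0\}$. Define
$$
v_j=\nabla^\perp\big((\chi_j-\chi_{j-1})G^E\big)\quad(1\le j\le m+1),\qquad v_\infty=\nabla^\perp\big((1-\chi_{m+1})G^E\big),
$$
and
$$a=u^E-v_0=v_1+\dots+v_{m+1}+v_\infty .$$

Use the extension $\Phi=U-v_\infty$ in (4), and add the quantities $R_{v_j}$. Since $\langle w,u^E-U\rangle=0$, we get
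$$
I_U(t)+\langle w(t),v_0\rangle=-\sum_{j=1}^{m+1}R_{v_j}(t)-\int_0^t\!\!\int u\otimes u:\nabla a+2\nu\int_0^t\langle Du,Dv_\infty\rangle. \tag{13}
$$
We estimate the three terms on the right. Let $0<\varepsilon\le\frac12$.

*The sum.* Lemma 2 applies to $v_j$, with $L\ge\ell$ comparable to $2^j\ell$ and $M=C(2^j\ell)^{-1/2}$. Choosing $q=\varepsilon2^{-j/8}(2^j\ell)^{1/2}\le1$ gives
$$
|R_{v_j}(t)|\le C\varepsilon2^{-j/8}\mathcal E(t)+C\varepsilon^{-2}2^{-j/4}T\ell^{-1/2}.
$$
Both terms are summable in $j$.

*The quadratic term.* Put $v=u-a=w+v_0\in H$ and $b=a\cdot\nabla a-\frac12\nabla|a|^2$. Tangency and the decay in Lemma 1 give
$$\int u\cdot\nabla|a|^2=\int v\cdot\nabla|a|^2=0.$$
Therefore
$$\int u\otimes u:\nabla a=\int v\otimes v:\nabla a+\langle b,v\rangle.$$
The field $b$ vanishes wherever $a$ is irrotational, so it is supported in $\{\ell/2\le r\le\ell\}$. Lemma 1 gives $\|b\|\le C\ell^{-1}$ and $\|\nabla a\|_\infty\le C\ell^{-3/2}$. Hence
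$$
\Big|\int u\otimes u:\nabla a\Big|\le C\ell^{-3/2}\|v\|^2+C\ell^{-1}\|v\|\le C\ell^{-3/2}\mathcal E+C\ell^{-1/2}.
$$

*The viscous term.* It is at most $C(\nu T\mathcal D(t))^{1/2}\le\varepsilon\mathcal E(t)+C\varepsilon^{-1}T$.

Fixing $\varepsilon$ small proves (12).

### 4.3. Conclusion

Let $\nu\le T\le T_0$, with $T_0$ small. Take $\ell=T^{2/3}$ in (12). Using (7) and $|\langle w,v_0\rangle|\le\frac14\mathcal E+C\ell$, we find
$$
\mathcal E(t)\le I_U(t)\le\frac12\mathcal E(t)+\frac CT\int_0^t\mathcal E+CT^{2/3}\qquad(t\le T).
$$
Gronwall's lemma gives the upper bounds in (b).

Next take $\ell=\Lambda T^{2/3}$ and average (12) in time. By (7),
$$
-\langle[w]_T,v_0\rangle\ge\Big(\frac34-C\Lambda^{-3/2}\Big)[\mathcal E]_T-C\Lambda^{-1/2}T^{2/3}.
$$
Fix $\Lambda$ large, and then reduce $T_0$ so that $\Lambda T_0^{2/3}\le r_0$. Part (a) gives
$$
-\langle[w]_T,v_0\rangle\ge cT^{2/3}. \tag{14}
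$$
The field $v_0$ is supported in $\{r\le\ell\}$ and satisfies $\|v_0\|\le CT^{1/3}$. This proves the lower bound in (b).

Inequality (14) is linear in $w$, and $v_0$ does not depend on $\nu$. So (14) passes to weak limits. Moreover, $\chi(r/\ell)G^E$ is an $H^1$ limit of functions in $C_c^\infty(\Omega\cap\{r<2\ell\})$ that are bounded by $CT^{1/3}$. Integrating by parts against them in (14) gives the vorticity bound in (c). ∎

## 5. Proof of Theorem B

For (a), take $q=\ell^{1/3}$ in (11) and use (6). The statement about $u^*$ follows by letting $\nu\to0$ and then $\ell\to0$.

For (b), let $F$ and $\sigma_*$ be as in Lemma 1, and put
$$
P=\frac{|F|^2-1}{|F-\sigma_*|^2},\qquad 
Q(u_0)=\int(\operatorname{curl}u_0)\,u_0\cdot\nabla P=\int u_0\otimes u_0:\nabla\nabla^\perp P .
$$
The function $P$ is harmonic and not affine. So at some point the symmetric matrix $\nabla\nabla^\perp P$ has a nonzero eigenvalue. A small vortex at that point, elongated along the corresponding eigenvector, has $Q\ne0$.

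Thus $Q$ is a nonzero continuous quadratic form, and $\{Q\ne0\}$ is open and dense in $C^\infty_{c,\sigma}(\Omega)$. Let $Q(u_0)\neq0$, and let $u^*$ be a Yudovich solution with vorticity $\omega$. We show that $u^*$ violates the conclusion of (a).

*Step 1: expansion at the edge.* Write $u^*=\nabla^\perp(\widetilde G\circ F)$, where $\widetilde G$ vanishes on the circle and $\nabla\widetilde G\in L^\infty_tL^2$. The function
$$-\Delta\widetilde G=(\omega\circ F^{-1})\,|(F^{-1})'|^2$$
is bounded. Hence $\widetilde G$ is locally $C^{1,1/2}$ up to the circle, uniformly in time. By (8), $u^*=K(t)S+o(r^{-1/2})$ uniformly in time, with $K$ bounded.

*Step 2: the vorticity stays away from the wall for a short time.* In the interior, $u^*\in L^\infty_tW^{1,p}_{\rm loc}$ for all finite $p$. By the renormalization theorem of [DL], $|\omega|$ solves
$$\partial_t|\omega|+\operatorname{div}(u^*|\omega|)=0,\qquad |\omega|(0)=|\operatorname{curl}u_0|.$$

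We may test this equation with Lipschitz functions that equal $1$ near $\partial\Omega$ and near infinity. Indeed, a cutoff at infinity produces a vanishing error because $u^*\omega\in L^1$. For the boundary cutoff $\theta_\varepsilon=1-\chi((|F|-1)/\varepsilon)$, a conformal change of variables gives
$$\int|u^*\cdot\nabla\theta_\varepsilon|\le C\varepsilon^{1/2},$$
since the angular derivative of $\widetilde G$ is $C^{1/2}$ and vanishes on the circle.

Let $\rho=\operatorname{dist}(\cdot,\operatorname{supp}u_0)$. Choose $\delta$ with $\{\rho\le3\delta\}\subset\Omega$, and let $M$ bound $|u^*|$ on this set. For $t\le\delta/M$, the function
$$\vartheta=\min\big(1,(\rho-Mt)_+/\delta\big)$$
satisfies $\partial_t\vartheta+u^*\cdot\nabla\vartheta\le0$. Testing with it gives $\int|\omega|\vartheta=0$. So $\omega(t)$ is supported in $\{\rho\le\delta\}$ for these times.

*Step 3: the singularity appears at once.* For these times, (8) and Green's formula give
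$$K(t)=\frac{c_*}{2\pi}\int\omega P,\qquad K'(t)=\frac{c_*}{2\pi}\int\omega\,u^*\cdot\nabla P .$$
As $t\to0$, we have $\omega(t)\rightharpoonup\operatorname{curl}u_0$, and $u^*(t)\to u_0$ locally uniformly. Thus $K'(t)\to c_*Q(u_0)/2\pi\ne0$. So $K$ is not zero almost everywhere on any interval $(0,T)$. By (a), $u^*$ is not a strong inviscid limit.

In a bounded domain, take $F$ onto the unit disk and let $P$ be the pullback of its Poisson kernel. Section 3 is unchanged, and (6) follows directly from the energy inequality. The proof is otherwise the same. ∎

## 6. Proof of Theorem C

We approximate Wagner's flow by Lipschitz fields that almost solve the linearized Euler equations. Equation (2) is what makes this possible. We then compare $u$ with these fields by the relative energy method.

### 6.1. Wagner's flow

Put $f=F+1/F$ and $\zeta=\xi+i\eta=f(z)$. The map $f$ sends $\Omega$ onto $\mathbb C\setminus[-2,2]$ and the edge to $2$. It sends $\Omega^\pm=\Omega\cap\{\pm y>0\}$ onto the two half-planes. We have
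$$
V_1=\nabla^\perp\operatorname{Im}f,\qquad V_2=\nabla^\perp G_2,\qquad G_2=-\operatorname{Re}(F-1/F).
$$

Since $h_+''(0)=0$, the boundaries of $\Omega^\pm$ are $C^{2,1}$ near the edge. By the Kellogg–Warschawski theorem, $f$ is $C^{2,1/2}$ up to the boundary, with $f'\ne0$, on the parts of $\Omega^\pm$ where $\xi\ge0$. Away from the edge, $F$ itself is $C^{2,1/2}$. In particular, $V_1\in W^{1,\infty}(\Omega)$.

Regard $J=|f'|^2$ as a function of $\zeta$. Then $V_1\cdot\nabla=J\partial_\xi$. On $[2,\infty)$, the function $J$ is positive, is of class $C^{1,1/2}$, and tends to $1$. The function $\Xi(t)=f(Z(t))=s+1/s$ satisfies
$$
\Xi'=J(\Xi),\qquad\Xi(0)=2,\qquad k=\sqrt{\frac{\Xi+2}{\Xi-2}} .
$$
Thus $k$ decreases to $1$ as $t\to\infty$, and $k(t)\sim ct^{-1/2}$ as $t\to0$. The Green function is
$$
\mathcal G(z,Z(t))=\frac1{2\pi}\log\Big|\frac{s(t)F(z)-1}{F(z)-s(t)}\Big|. \tag{15}
$$

**Lemma 5.** *Equation (2) has a unique solution $d\Gamma$ among positive measures on $[0,\infty)$. Its total mass is $4\pi$, and $\Gamma$ is $\frac12$-Hölder with $\Gamma(0)=0$. Moreover, $W\in C([0,\infty);H)$, $W(0)=0$, and $\mathsf L(t)\to4\pi$ as $t\to\infty$ outside a null set.*

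*Proof.* The Laplace transform of $k$ satisfies
$$p\,\hat k(p)=1+\int_0^\infty(1-e^{-pt})\,|k'(t)|\,dt .$$
This is a Bernstein function, so its reciprocal is completely monotone. By Bernstein's theorem, $4\pi/(p\hat k(p))$ is the Laplace transform of a positive measure $d\Gamma$ [SSV, Chapters 1 and 3]. This measure solves (2). Letting $p\to0$ shows that its mass is $4\pi$. Uniqueness follows by taking Laplace transforms.

By (2) and the monotonicity of $k$, an interval of length $h\le1$ has measure at most $4\pi/k(2h)\le Ch^{1/2}$. This proves the Hölder bound.

Green's energy identity reads
$$
\langle W(t_1),W(t_2)\rangle=\iint\mathcal G\big(Z(t_1-t'),Z(t_2-t'')\big)\,d\Gamma(t')\,d\Gamma(t''),
$$
where the kernel is taken to be zero if either time argument is nonpositive. By (15), the kernel is continuous off the line $t_1-t'=t_2-t''$. For bounded times it is at most
$$C\big(1+\big|\log|t_1-t'-t_2+t''|\big|\big).$$
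By the Hölder bound, this line is a null set and the kernels are bounded in $L^2(d\Gamma\otimes d\Gamma)$. So the integral is finite and, by Vitali's theorem, continuous in $(t_1,t_2)$. This proves the claims about $W$.

Finally, $(s-s^{-1})'=jk$, where $j=J(\Xi)\,\Xi/(\Xi+2)$ is bounded and tends to $1$. Split the integral defining $\mathsf L$ at $t'=t/2$, and use (2) and $k\ge1$. For almost every $t$,
$$
|\mathsf L(t)-4\pi|\le4\pi\sup_{[t/2,\infty)}|j-1|+C\big(4\pi-\Gamma(t/2)\big).
$$
The right side tends to zero. ∎

### 6.2. Lipschitz approximation

Let $\mathbb P$ be the orthogonal projection onto $H$. Put
$$\mathcal Lv=\partial_tv+V_1\cdot\nabla v+v\cdot\nabla V_1,$$
with derivatives computed separately in $\Omega^+$ and $\Omega^-$.

**Lemma 6.** *For all $T,\varepsilon>0$ there is a divergence-free field $\tilde v$, tangent to $\partial\Omega$, such that*
$$\tilde v-e_2\in L^\infty(0,T;H^1\cap W^{1,\infty}(\Omega)),\qquad \tilde v-V_2\in C^1([0,T];H),$$
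*and*
$$\sup_{t\le T}\big(\|\tilde v-V_2-W\|+\|\mathbb P\mathcal L\tilde v\|\big)\le\varepsilon .$$

*Proof. Step 1: averaging in time.* Take $\lambda\le1$ and a nonnegative $\varrho\in C_c^\infty(0,\lambda)$ with integral $1$. Set
$$v(t)=V_2+\int\varrho(\tau)W(t+\tau)\,d\tau .$$
By Lemma 5, $\|v-V_2-W\|\le\varepsilon/2$ on $[0,T]$ if $\lambda$ is small. Fix such a $\lambda$.

Put $g(t)=\int\varrho(t'-t)\,d\Gamma(t')$. This function is smooth and vanishes for $t\le-\lambda$. We have $v=\nabla^\perp(\Psi\circ f)$, where
$$\Psi\circ f=G_2+\int_0^\infty\mathcal G(\cdot,Z(\tau))\,g(t-\tau)\,d\tau .$$
The function $\Psi$ is even in $\eta$ and vanishes on $[-2,2]$. It is harmonic off the slit and the *wake* $\{\xi>2,\ \eta=0\}$. Across the wake, $\Psi_\eta$ jumps by $-\mu$, where
$$\mu(t,\Xi(\tau))=\frac{g(t-\tau)}{J(\Xi(\tau))}.$$

The density $\mu$ is smooth in $t$ with values in $C^{1,1/2}([2,\infty))$. For $t\le T$ it is supported in $[2,\Xi(T+1)]$. Its definition and the time average of (2) give
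$$
\partial_t\mu+\partial_\xi(J\mu)=0,\qquad\int_2^\infty\sqrt{\frac{\xi+2}{\xi-2}}\,\mu(t,\xi)\,d\xi=4\pi\qquad(t\ge0). \tag{16}
$$

*Step 2: regularity at the edge.* Differentiating (15) and $G_2$, we find
$$
\Psi_\eta+i\Psi_\xi=\frac{-i\,\mathcal B(t,\zeta)}{\sqrt{\zeta^2-4}},\qquad 
\mathcal B(t,\zeta)=\zeta+\frac1{2\pi}\int_2^\infty\frac{\sqrt{\xi'^2-4}\;\mu(t,\xi')}{\zeta-\xi'}\,d\xi' .
$$
The second identity in (16) says exactly that $\mathcal B(t,2)=0$.

Near $\xi'=2$, the numerator of the integrand, extended by zero, is a multiple of $(\xi'-2)_+^{1/2}$ plus a $C^{1,1/2}$ function. By the Plemelj–Privalov theorem, the Cauchy integral of a compactly supported $C^{1,1/2}$ function is $C^1$ up to the real axis from either side. Hence, near $\zeta=2$,
$$\mathcal B=c(t)\sqrt{2-\zeta}+\mathcal B_1,$$
where $\mathcal B_1$ is $C^1$ up to the axis from either side and $\mathcal B_1(t,2)=0$.

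In each half-plane, $\sqrt{2-\zeta}/\sqrt{\zeta^2-4}$ is smooth up to $\zeta=2$. So near that point,
$$|\nabla\Psi|\le C,\qquad|\nabla^2\Psi|\le C|\zeta-2|^{-1/2}.$$
The same argument applies to all time derivatives of $\Psi$. Away from $\pm2$, $\Psi$ is $C^2$ up to the axis from either side. Therefore $\Psi\in C^1([0,T];H^2)$ on bounded open subsets of $\{\xi>0,\ \eta>0\}$.

*Step 3: the equation.* By Step 2 and the decay at infinity, $\mathcal Lv\in L^2(\Omega)$. Off the wake, $V_1$ and $v$ are irrotational. There $\mathcal Lv=\partial_tv+\nabla(V_1\cdot v)$, which is irrotational as well.

On the wake we have $v_1=f'\Psi_\eta$, $V_1\cdot v=J\Psi_\eta$ and $\partial_x=f'\partial_\xi$. The tangential component of $\mathcal Lv$ therefore jumps by
$$-f'\,\big(\partial_t\mu+\partial_\xi(J\mu)\big)=0.$$
So $\mathcal Lv$ is curl-free in all of $\Omega$. Being square integrable, it has no circulation at infinity. It is thus a gradient, and $\mathbb P\mathcal Lv=0$.

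*Step 4: smoothing the sheet.* Choose $\theta\in C_c^\infty(\{\xi>0\})$, even in $\eta$ and equal to $1$ near $[2,\Xi(T+1)]$. The velocity generated by $(1-\theta)\Psi$ is already in $W^{1,\infty}(\Omega)$.

Write $\theta\Psi=\psi(t,\xi,|\eta|)$. By Step 2, $\psi\in C^1([0,T];Y)$, where
$$Y=\{\psi\in H^2(\mathbb R^2_+):\ \psi(\xi,0)=0\text{ for }\xi\le2\}.$$

Functions smooth up to the boundary are dense in $Y$. To see this, take any smooth $H^2$ approximations of an element of $Y$. Its trace lies in $H^{3/2}(\mathbb R)$ and is supported in $[2,\infty)$. By translation and mollification, this trace is a limit of functions in $C_c^\infty(2,\infty)$. Correct the approximations to have these traces, using the standard lifting $H^{3/2}(\mathbb R)\to H^2(\mathbb R^2_+)$.

We can therefore approximate $\psi$ in $C^1([0,T];Y)$ by smooth functions $\tilde\psi$, supported in a fixed compact subset of $\{\xi>0\}$. Put
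$$\psi_\delta(t,\xi,\eta)=\tilde\psi\big(t,\xi,\sqrt{\eta^2+\delta^2}-\delta\big).$$
This function is smooth in the plane and vanishes on $[-2,2]$. By dominated convergence, it tends to $\tilde\psi(t,\xi,|\eta|)$ as $\delta\to0$ in the norm
$$\sup_{t\le T}\big(\|\nabla\psi\|_{L^2}+\|\partial_t\nabla\psi\|_{L^2}+\|\partial_\xi\nabla\psi\|_{L^2}\big).$$

Because $V_1\cdot\nabla=J\partial_\xi$, this norm controls both $\nabla^\perp(\psi\circ f)$ and $\mathcal L\nabla^\perp(\psi\circ f)$ in $L^2$, for functions with the given support. Hence
$$\tilde v=\nabla^\perp\big(((1-\theta)\Psi+\psi_\delta)\circ f\big)$$
has the required properties, once $\tilde\psi$ is close to $\psi$ and $\delta$ is small. ∎

### 6.3. Convergence of the velocity

We use the relative energy argument of [IP, Pa]. Fix $\varepsilon$, take $\tilde v$ from Lemma 6, and put $a=V_1+\gamma\tilde v$. Since $V_1$ is a steady Euler solution,
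$$
\|\mathbb P(\partial_ta+a\cdot\nabla a)\|=\|\mathbb P(\gamma\mathcal L\tilde v+\gamma^2\tilde v\cdot\nabla\tilde v)\|\le|\gamma|\varepsilon+C_\varepsilon\gamma^2 .
$$
Also $\|u_0-a(0)\|\le|\gamma|\varepsilon$, because $W(0)=0$.

Since $\alpha<\infty$, we have $u-a\in L^2(0,T;\mathcal V)$. In two dimensions this is an admissible test function in (3). Using $\mathcal A(u,u-a)\ge-\frac14\mathcal A(a,a)$, we obtain
$$
\frac12\frac d{dt}\|u-a\|^2\le\|\nabla a\|_\infty\|u-a\|^2+(|\gamma|\varepsilon+C_\varepsilon\gamma^2)\|u-a\|+C_\varepsilon(\nu+\alpha).
$$
For small $\gamma$, $\|\nabla a\|_\infty\le\|\nabla V_1\|_\infty+1$. Gronwall's lemma and Lemma 6 give
$$
\sup_{t\le T}\Big\|\frac{u-u^E}\gamma-W\Big\|\le C_T\,\varepsilon+C_{T,\varepsilon}\Big(|\gamma|+\frac{\sqrt{\nu+\alpha}}{|\gamma|}\Big),
$$
where $C_T$ does not depend on $\varepsilon$. Take the limit in the theorem, and then let $\varepsilon\to0$. This proves the first assertion.

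### 6.4. Convergence of the lift

For large $\rho$, use in (4) the extension
$$\Phi=e_2-V_2+\nabla^\perp\big(\chi(|z|/\rho)\,G_2\big).$$
It equals $e_2$ for $|z|\le\rho/2$, and $\|\nabla\Phi\|_{L^1}\le C\rho$.

Fix $\rho$. After integration by parts, the viscous term in (4) is $O(\nu)=o(\gamma)$. D'Alembert's theorem says that $\int u^E\otimes u^E:\nabla\Phi=0$. The expansion of $u$ therefore gives, uniformly for $t\le T$,
$$
\frac{I_{e_2}(t)}\gamma\ \longrightarrow\ -\langle W(t),\Phi\rangle+\int_0^t\!\!\int(V_1\otimes W+W\otimes V_1):\nabla\Phi .
$$

By (15), $W=O(|z|^{-2})$ at infinity, so the double integral is $O(1/\rho)$. The field $W$ is orthogonal to the gradient $e_2-V_2$. Hence, for $\rho>2Z(T)$,
$$
-\langle W(t),\Phi\rangle=-\int_0^tG_2(Z(t-t'))\,d\Gamma(t')=\int_0^t(s-s^{-1})(t-t')\,d\Gamma(t')=\int_0^t\mathsf L .
$$
Letting $\rho\to\infty$ proves the second assertion. The long-time limits were proved in Lemma 5. ∎
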